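\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}
\newtheorem{ntt}{Notations}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Ob}{\bar{\mathcal{O}}(1)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Greatest common divisors of units on curves]
{Greatest common divisors of units on curves\\
- bounds by the Euler characteristic alone -}
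\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u,v$ be units on a smooth complex affine curve, multiplicatively independent modulo constants. We bound the degree of $\gcd(u-1,v-1)$ in terms of the Euler characteristic of the curve \textit{only}. This removes the degrees of $u$ and $v$ from the inequality of Corvaja and Zannier, in every genus.

We bound in the same way the number of points where $u$ and $v$ are both roots of unity, and the number of multiple zeros of $1+u+v$. All three bounds come from a uniform lower bound for heights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns pairs of units on an affine curve $U=X\setminus S$, where $X$ is a smooth projective complex curve of genus $g$ and $S$ is finite. We put $\chi(U):=2g-2+\#S$, and call $u,v\in\mathcal{O}(U)^{*}$ \textit{independent} if no monomial $u^{a}v^{b}$ with $(a,b)\neq(0,0)$ is constant. For independent units, Corvaja and Zannier \cite[Corollary 2.3]{CZ} showed that
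$$\deg\gcd(u-1,v-1):=\sum_{x\in U}\min\{\operatorname{ord}_{x}(u-1),\operatorname{ord}_{x}(v-1)\}$$
is at most $3\sqrt[3]{2}\,(\deg u\cdot\deg v\cdot\chi(U))^{1/3}$, and deduced cases of Vojta's conjecture over function fields. We settle the problem of whether the degrees are needed in such a bound at all.

\begin{Thm}[cf.\ \S\ref{S.conseq}]\label{main}
For each $\chi\ge1$ there is a constant $c(\chi)$ with the following property. Let $u,v$ be independent units on a smooth complex affine curve $U$ with $\chi(U)\le\chi$. Then
\begin{enumerate}
\item $u(x)$ and $v(x)$ are both roots of unity for at most $c(\chi)$ points $x\in U$,
\item $\deg\gcd(u-1,v-1)\le c(\chi)$,
\item $1+u+v$ either vanishes identically or has at most $c(\chi)$ multiple zeros in $U$.
\end{enumerate}
\end{Thm}

Geometrically, take an irreducible curve in $\mathbb{G}_{m}^{2}$ which is not a translate of a subtorus. The number of its torsion points and the multiplicities of its singular points are then bounded by the topology of its normalization.

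\begin{Rem}
Let us compare with earlier work. Ailon and Rudnick \cite{AR} bounded the gcd when $u,v$ are powers of two fixed polynomials. If $u,v$ range over the group generated by finitely many fixed independent functions, boundedness follows from the work of Bombieri, Masser and Zannier (\cite{BMZ}, cf.\ also \cite{Os}). Those bounds depend on the fixed functions. The bound of Beukers and Smyth \cite{BSm} for torsion points grows with the area of the Newton polygon.

For a curve inside its Jacobian, bounds by the genus are due to Dimitrov, Gao, Habegger and K\"uhne \cite{DGH,Ku} and to Yuan \cite{Y3}. There the genus bounds the degree. Our curves do not form a bounded family in any torus: on an elliptic curve punctured at $O$ and at two points of large prime order $N$, every non-constant unit has degree at least $N$ if those two points generate the $N$-torsion. For the analogous gcd problem in abelian varieties, Dolce and Zucconi \cite{DZ} recently obtained a bound polylogarithmic in the degree.
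\end{Rem}

Although Theorem \ref{main} is geometric, our proof is arithmetic. What we prove in \S\ref{S.gen} is the following, where $h$ is the absolute logarithmic Weil height.

\begin{Thm}[cf.\ \ref{gen}]\label{main.ht}
For each $\chi\ge1$ there are $c_{1},c_{2}>0$ with the following property. Let $u,v$ be independent units on a smooth affine curve $U$ over $\Qb$ with $\chi(U)\le\chi$. Then at most $c_{2}$ points $x\in U(\Qb)$ satisfy
$$h(w(x))\le c_{1}\deg w\qquad\text{for all }w=u^{a}v^{b},\ a,b\in\mathbb{Z}.$$
\end{Thm}

We argue with a sequence of counterexamples, so the constants are not made explicit. We rescale the lattice of monomials until it has a well-rounded basis $f$ of bounded degree, and study how $f$ degenerates.

In \S\ref{S.prim} we treat the case where $f$ does not approximately factor through a covering. We show that $X$ then has an embedding of bounded degree whose height is controlled by that of $f$. As in Ullmo's and Zhang's proofs of the Bogomolov conjecture \cite{Ul,Zh2}, we use that the difference map contracts the diagonal. We exploit this through Zariski decomposition and Weil reciprocity.

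In \S\ref{S.gen} we write a general $f$ as a product of factors of widely separated degrees, give each factor its own variable, and apply the method of Thue, Siegel, Dyson and Roth in the style of \cite{EV,Vo}.

The appendix states the known results we use and proves a Cauchy estimate. It does not depend on the results of \S\S\ref{S.prim}--\ref{S.gen}.

\section{Degenerating sequences of units}\label{S.prim}

\subsection{Setting}

\begin{ntt}
We fix a non-principal ultrafilter on $\mathbb{N}$. Every object below is a sequence indexed by $\nu\in\mathbb{N}$. We suppress $\nu$, and assertions are meant for a set of $\nu$ in the ultrafilter. \textit{Constant} and \textit{bounded} refer to independence of $\nu$.

We write $a\ll b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\ll b\ll a$. For $a\ge0$ and $b>0$, either $b\ll a$ or $a=o(b)$. Estimates involving a variable point are uniform in that point. A \textit{general} point is one outside a finite set, whose size need not be bounded. From now on, curves are smooth, projective, defined over $\Qb$ and of bounded genus, except for curves lying on a surface.

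We use adelic $\Q$-line bundles \cite{Zh1}, with absolute heights and intersection numbers. Sums $\sum_{\p}$ over the places of a number field carry the usual weights. A \textit{small section} of $\bar D$ is a non-zero section of a positive multiple with sup norm $\le1$ at every place. Its divisor is divided by that multiple. For $c\in\mathbb{R}$, we obtain $\bar D+c$ by multiplying the archimedean norms by $e^{-c}$. We write $\ess$ for the essential minimum.

On a Jacobian, $|\cdot|^{2}$ is the N\'eron--Tate height of twice the theta divisor.
\end{ntt}

\begin{ntt}
A \textit{$\Q$-function} on $X$ is an element $w\in\Qb(X)^{*}\otimes\Q$. Its divisor, degree and heights $h(w(y))$ are defined by homogeneity. So is the nef bundle $w^{*}\Ob$, where $\Ob$ has the canonical metric.

A \textit{tuple} is $f=(w_{1},\dots,w_{r})$ where $r$ and the number of \textit{punctures}, i.e.\ of zeros and poles, are bounded. We write $\dv f=\sum m_{q}q$ with $m_{q}\in\Q^{r}$, and $|m_{q}|$ for the $\ell^{1}$-norm. We put
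$$\bar L_{f}:=\sum_{a}w_{a}^{*}\Ob,\qquad \deg f:=\sum_{a}\deg w_{a},\qquad h_{f}:=h_{\bar L_{f}}.$$

A \textit{model} of $X$ is an embedding $X\subset\PP^{n}$ with $n$ and the degree bounded. Given one, we put $\bar N:=\Ob|_{X}$, let $h(X)$ be $1$ plus the height of the Chow form, and put $H(y):=h(X)+h(y)$.
\end{ntt}

Each $w^{*}\Ob$ has small sections cutting out the zeros and the poles of $w$. Also, each $y$ lies on a hyperplane of height $\le h(y)$ not containing $X$. By nefness we get
\begin{equation}\label{easy}
\sum_{q}|m_{q}|\,h(q)\le2\bar N\cdot\bar L_{f},\qquad
h_{f}(y)\ll\bar N\cdot\bar L_{f}+\deg f\cdot H(y).
\end{equation}

\begin{Lem}\label{compare}
Let $f$ be a tuple with $\deg f\asymp1$ on a curve with a model, and put $W:=h(X)+\bar N\cdot\bar L_{f}$. Then $H(y)\ll h_{f}(y)+W$ for every $y$ which is not a puncture.
\end{Lem}

\begin{proof}
Let $\psi$ be a non-constant ratio of two coordinates. Then $\bar L_{\psi}\cdot\bar L_{f}\le W$, and $H(y)\ll h_{\psi}(y)+h(X)$ by Fact \ref{F.fam}(1). In particular we may suppose $\psi(y)\neq0,\infty$.

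Let $\epsilon>0$ be a small rational constant and define $a$ by $a\deg f=\deg\psi+\epsilon$. By Fact \ref{F.vol}(1), $a\bar L_{f}-\bar L_{\psi}+CW/\epsilon$ has a small section. This bundle has degree $\epsilon$, so the section has index $\ll\epsilon$ at $y$.

Apply Proposition \ref{Cauchy} with $k=0$, letting $S_{0}$ consist of the punctures of $\psi$ and those of $f$ with $|m_{q}|\gg1$. By \eqref{easy}, these have $H\ll W$. The other punctures satisfy $\sum|m_{q}|=o(1)$ and $\sum|m_{q}|H(q)\ll W$. Hence
$$h_{\psi}(y)\ll h_{f}(y)+W/\epsilon+(\sqrt{\epsilon}+o(1))H(y),$$
with a constant independent of $\epsilon$. It remains to take $\epsilon$ small.
\end{proof}

\subsection{Null correspondences}

Let $f$ be a tuple on $X$ with set of punctures $S$. By repeatedly blowing up nodes of the boundary $(S\times X)\cup(X\times S)$, we get a surface $Y\to X\times X$ on which suitable powers of all the $w_{a}(x)/w_{a}(y)$ are morphisms to $\PP^{1}$. On $Y$ we define the nef bundles
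$$\bar M=\bar M_{f}:=\sum_{a}\Bigl(\frac{w_{a}(x)}{w_{a}(y)}\Bigr)^{*}\Ob,\qquad \bar L_{i}:=p_{i}^{*}\bar L_{f}\quad(i=1,2).$$
The bundle $\bar L_{1}+\bar L_{2}-\bar M$ has a small section.

A \textit{correspondence} is an irreducible curve $\Gamma\subset X\times X$ dominating both factors. We identify it with its strict transform, and write $|\Gamma|$ for the sum of the degrees of its two projections. Then $M\cdot\Gamma$ is the degree of $f(x)/f(y)$ on the normalization of $\Gamma$. In particular $M\cdot\Delta=0$ for the diagonal $\Delta$.

The log canonical divisor of $Y$ is the pull-back of that of $X\times X$. So $K_{Y}\cdot\Gamma\ll|\Gamma|$, and adjunction gives
\begin{equation}\label{adj}
-\Gamma^{2}\ll|\Gamma|.
\end{equation}

\begin{Def}
A tuple $f$ is \textit{balanced} if $\deg f\ll1$ and $M_{f}^{2}\gg1$. (Then $\deg f\asymp1$.) A correspondence is \textit{null} if $M_{f}\cdot\Gamma=o(|\Gamma|)$. A balanced tuple is \textit{primitive} if $\Delta$ is its only null correspondence.
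\end{Def}

If $f$ is primitive, then $M\cdot\Gamma\gg|\Gamma|$ uniformly for $\Gamma\ne\Delta$, as one sees by taking a nearly worst $\Gamma$ for each $\nu$. For a covering $\pi$ of degree $d$, we call $\operatorname{Norm}_{\pi}(f)^{1/d}$ the \textit{mean} of $f$ along $\pi$.

\begin{Lem}\label{quot}
Let $f$ be balanced. There is a covering $\pi\colon X\to X'$ of bounded degree such that the null correspondences are the components of $X\times_{X'}X$. The mean $f'$ of $f$ along $\pi$ is primitive, and $\deg(f/\pi^{*}f')=o(1)$.
\end{Lem}

\begin{proof}
Let $\epsilon>0$ be a small constant, and let $Z$ be a reduced finite sum of correspondences with $M\cdot\Gamma\le\epsilon|\Gamma|$. We have $|Z|=Z\cdot T$, where $T$ is the sum of the two fibre classes. Write $Z=\alpha M+Z'$ with $Z'\cdot M=0$, so that $0\le\alpha\ll\epsilon|Z|$. The Hodge index theorem gives
$$|Z|\ll\epsilon|Z|+\sqrt{-Z'^{2}}.$$
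For $\epsilon$ small, it follows that $-Z^{2}\gg|Z|^{2}$. But $-Z^{2}\ll|Z|$ by \eqref{adj}, so $|Z|$ is bounded. Thus there are finitely many null correspondences. Each has bounded degree, and so satisfies $M\cdot\Gamma=o(1)$.

Their union contains $\Delta$ and is symmetric. It is closed under composition, because $f(x)/f(z)=(f(x)/f(y))(f(y)/f(z))$ and $\deg$ is subadditive. So it is generically an equivalence relation, and we let $\pi$ be the quotient.

The tuple $f/\pi^{*}f'$ is the geometric mean of $f(x)/f(y)$ over the $y$ equivalent to $x$, so it has degree $o(1)$. In general $M_{f_{1}}+M_{f_{2}}-M_{f_{1}f_{2}}$ is effective on a common blow-up. Hence multiplying by a tuple of degree $o(1)$ changes $M^{2}$ by $o(1)$, and $f'$ is balanced. Finally, the preimage of a null correspondence of $f'$ consists of null correspondences of $f$. So $f'$ is primitive.
\end{proof}

\begin{Lem}\label{transl}
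Let $f$ be balanced.
\begin{enumerate}
\item For every small rational constant $t>0$, the bundle $D:=M-tL_{1}$ has $\vol(D)\ge M^{2}-O(t)\gg1$, and for all $c\in\mathbb{R}$,
$$\avol(\bar M-t\bar L_{1}+c)\ge3c\vol(D)-O(\bar L_{f}^{2}).$$
\item For constant tuples $a,b\in(\Qb^{*}\otimes\Q)^{r}$, we have $h(a/b)\ll\bar L_{af}^{2}+\bar L_{bf}^{2}$. Here the height of a tuple is the sum of the heights of its entries.
\end{enumerate}
The constants depend only on the bounds for $\deg f$ and $M^{2}$.
\end{Lem}

\begin{proof}
We have $\bar M^{2}\cdot\bar L_{1}\le(\bar L_{1}+\bar L_{2})^{2}\cdot\bar L_{1}\ll\bar L_{f}^{2}$. So (1) follows from Siu's inequality and Fact \ref{F.vol}(1).

For (2) we may assume $b=1$. Let $\epsilon>0$ be arbitrary. By (1), the inequality
$$h_{f}(x)\ll h(f(x)/f(y))+\bar L_{f}^{2}+\epsilon$$
holds on a dense open subset of $X\times X$. By Fact \ref{F.vol}(2), this subset contains a pair with $h_{af}(x),h_{af}(y)\ll\bar L_{af}^{2}+\epsilon$. Now use $h(a)\le h_{af}(x)+h_{f}(x)$ and let $\epsilon\to0$.
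\end{proof}

\subsection{The primitive case}

\begin{Thm}\label{prim}
If $f$ is primitive, then $X$ has a model with
$$h(X)+\bar N\cdot\bar L_{f}\ll\bar L_{f}^{2}.$$
\end{Thm}

\begin{proof}
Put $\bar L:=\bar L_{f}$ and let $g$ be the genus of $X$. Among the models whose degree and ambient dimension are at most $6g+4$, choose one for which $W:=h(X)+\bar N\cdot\bar L$ is minimal up to a factor $2$.

Suppose that $\bar L^{2}=o(W)$. Choose $c>0$ with $\bar L^{2}=o(c)$ and $c=o(W)$, and call a point \textit{low} if $h_{f}\le c$. There are infinitely many low points by Fact \ref{F.vol}(2). General ones have $H\ll W$ by Lemma \ref{compare}.

\begin{Step}[The diagonal is a fixed component]
Let $D=M-tL_{1}$ be as in Lemma \ref{transl}, with Zariski decomposition $D=Q+B$ and nef part $Q$. The class $M-Q$ is effective and $M^{2}-Q^{2}\ll t$. So $Q\cdot(M-Q)$ and $(M-Q)^{2}$ are $O(t)$.

A correspondence $\Gamma$ in the support of $B$ has $Q\cdot\Gamma=0$. By the Hodge index theorem and \eqref{adj},
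$$M\cdot\Gamma=(M-Q)\cdot\Gamma\ll\sqrt{t}\,\sqrt{-\Gamma^{2}}\ll\sqrt{t}\,|\Gamma|.$$
We fix $t$ so small that this forces $\Gamma=\Delta$. Let $s$ be the coefficient of $\Delta$ in $B$. Since $B\cdot\Delta\le D\cdot\Delta=-t\deg f$, we get $s\gg1$ from \eqref{adj}.
\end{Step}

\begin{Step}[Fujita approximation]
Put $\bar D:=\bar M-t\bar L_{1}+c$. By Lemma \ref{transl} and Fact \ref{F.vol}(3), on a further blow-up we can write $\bar D=\bar A+\bar E$. Here $\bar A$ is nef with $\bar A^{3}\ge3cQ^{2}-o(c)$, and $\bar E$ has a small section $e$.

On the other hand,
$$\ess(\bar A)\le\ess(\bar D)\le c+2\ess(\bar L)=c+o(c).$$
So Fact \ref{F.vol}(2) gives $A^{2}\ge Q^{2}-o(1)$.

Push $A$ and $\dv e$ forward to $Y$, obtaining $A_{0}$ and $E_{0}$. Then $A_{0}$ is nef and $A_{0}^{2}\ge A^{2}$. By minimality of the negative part, $E':=E_{0}-B$ is effective. As $E'\equiv Q-A_{0}$ and $(Q+A_{0})\cdot E'=o(1)$, both $Q\cdot E'$ and $E'^{2}$ are $o(1)$. By the Hodge index theorem, $E'$ has degree $o(1)$ on the slices $\{x\}\times X$.
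\end{Step}

\begin{Step}[Functions with essentially one zero and one pole]
\begin{Claim}\label{phi}
For general low points $x,x'$ there is a $\Q$-function $\varphi$ with $\dv\varphi=s(x-x')+\sum a_{y}y$ such that
$$\sum|a_{y}|=o(1),\qquad\sum|a_{y}|H(y)=o(W),$$
and $h(\varphi(z))\ll h_{f}(z)+o(W)$ for general $z$.
\end{Claim}

Let a subscript $x$ denote restriction to $\{x\}\times X$. We have
$$\bar A_{x}+\bar E_{x}=\bar M_{x}-t\,h_{f}(x)+c,\qquad \bar M_{x}\cdot\bar L\le\bar L^{2}+h_{f}(x)\deg f\ll c.$$
Thus the non-negative numbers $\bar A_{x}\cdot\bar L$ and $\bar E_{x}\cdot\bar L$ are $\ll c$.

By Fact \ref{F.vol}(4), $\|\bar Z\|^{2}:=-\bar Z^{2}$ defines a seminorm on bundles of degree zero. For $\bar G$ nef and $a=\deg G/\deg L$, we have $\|\bar G-a\bar L\|^{2}\le2a\,\bar G\cdot\bar L$. Apply this to $\bar M_{x},\bar A_{x},\bar M_{x'},\bar A_{x'}$ and $\bar N$. For $\bar Z:=\bar E_{x}-\bar E_{x'}$ we find
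$$\|\bar Z\|^{2}\ll c,\qquad|\bar Z\cdot\bar L|\ll c,\qquad|\bar Z\cdot\bar N|\ll\sqrt{cW}.$$

Take a rational $\epsilon\asymp\sqrt{c/W}$. By Fact \ref{F.vol}(4), $\bar Z+\epsilon\bar L+c'$ has a small section $\tau_{1}$ for some $0<c'\ll\sqrt{cW}$. Let $\tau_{2}$ be a small section of $\epsilon\bar L$. After passing to common multiples, define
$$\varphi:=\frac{e_{x}\tau_{2}}{e_{x'}\tau_{1}}.$$
This is a ratio of two small sections of $\bar E_{x}+\epsilon\bar L+c'$. Since $h_{\bar E_{x}}(z)\le h_{f}(x)+h_{f}(z)+c$ for general $z$, the bound for $h(\varphi(z))$ follows.

The components of $E_{0}$ of the form $X\times\{q\}$ cancel in $\dv\varphi$. So $\sum a_{y}y$ comes from $\dv\tau_{1}$, $\dv\tau_{2}$ and the correspondences in $E'$. The first two have degree $\ll\epsilon$, and intersecting with $\bar N$ shows that they contribute $o(W)$ to $\sum|a_{y}|H(y)$. The correspondences in $E'$ cut out on each of the two slices an effective divisor of degree $o(1)$, which avoids the punctures and has $\bar L$-height $\ll c$. By Lemma \ref{compare} it also contributes $o(W)$. This proves the claim.

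By Cauchy--Schwarz and Fact \ref{F.fam}(3), the claim implies
\begin{equation}\label{NT}
|x-x'|^{2}=o(W)\qquad\text{for general low }x,x'.
\end{equation}
\end{Step}

\begin{Step}[A better model]
We will show that $1=o(W)$, and find a competing model in which infinitely many low points have height $o(W)$. For that model $h(X)=o(W)$ by Fact \ref{F.fam}(1), and $\bar N\cdot\bar L\ll\ess(\bar N+\bar L)=o(W)$. This contradicts the choice of $W$.

If $g\ge2$, then \eqref{NT} and Fact \ref{F.Bog}(1) give
$$\max\{1,h_{\rm Fal}(X)\}+|(2g-2)x-K_{X}|^{2}=o(W)$$
for general low $x$. The model of Fact \ref{F.fam}(4) is as required.

Let $g\le1$. If $g=0$, let $\pi\colon X\to\PP^{1}$ be an isomorphism. If $g=1$, take a general low point $p$ as origin and let $\pi$ be the quotient by $-1$. In both cases $\pi$ has infinitely many fibres on which $h_{f}=o(W)$. Indeed, for $g=1$ let $\bar\Theta$ be the nef bundle with height $|y-p|^{2}$. Then $\bar\Theta\cdot\bar L\ll\ess(\bar\Theta+\bar L)=o(W)$ by \eqref{NT}. So Fact \ref{F.vol}(1) gives $h_{f}(y)\ll|y-p|^{2}+o(W)$ for general $y$, and the fibres through general low points will do.

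Take general low points $x_{0},\dots,x_{3}$ with distinct images, and the functions $\varphi$ of Claim \ref{phi} for the pairs $(x_{i},x_{0})$. After that, choose three general fibres as above. Let $\psi$ be the M\"obius transform of $\pi$ sending them to $0,1,\infty$. Their points have $H\ll W$ by Lemma \ref{compare}.

Apply Weil reciprocity $\psi(\dv\varphi)=\varphi(\dv\psi)$, and the same for $1-\psi$. With Fact \ref{F.fam}(2) and $s\gg1$, it shows that
$$\frac{\psi(x_{i})}{\psi(x_{0})}\quad\text{and}\quad\frac{1-\psi(x_{i})}{1-\psi(x_{0})}\qquad(i=1,2,3)$$
have height $o(W)$. Hence $1=o(W)$ by Fact \ref{F.Bog}(2), and the cross-ratio of the four points $\pi(x_{i})$ has height $o(W)$.

Now fix $x_{0},x_{1},x_{2}$ and vary $x_{3}$. We obtain a M\"obius transform of $\pi$ which has height $o(W)$ at general low points. For $g=0$ this is the required model. For $g=1$, do the same with a second origin $p'$ such that $2p\not\sim2p'$. The two functions embed $X$ in $\PP^{1}\times\PP^{1}\subset\PP^{3}$, giving the required model.\qedhere
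\end{Step}
\end{proof}

\section{The general case}\label{S.gen}

This section proves the following, and then deduces the theorems of the introduction.

\begin{Thm}\label{gen}
Let $f$ be a balanced tuple on $X$. There is a constant $c>0$ such that the number of $x\in X(\Qb)$ with $h_{f}(x)\le c$ is bounded.
\end{Thm}

We cannot simply replace $f$ by its mean. A factor of degree $o(1)$ may take values of large height, if its branch points or its punctures are high. We treat these two causes in turn.

\subsection{A tower of coverings}

Let $X\to X_{0}$ be the covering given by Lemma \ref{quot}, let $g_{0}$ be the mean of $f$, and put $\eta_{0}:=1$. Suppose we have constructed $X\to X_{j}\to\dots\to X_{0}$ and tuples $g_{i}$ on $X_{i}$ such that $g_{0}\cdots g_{j}$ is the mean of $f$ on $X_{j}$ and
$$G_{j}:=(g_{0},g_{1}^{1/\eta_{1}},\dots,g_{j}^{1/\eta_{j}})$$
is primitive on $X_{j}$. We omit pull-backs from the notation.

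Put $r_{j}:=f/(g_{0}\cdots g_{j})$. Its mean on $X_{j}$ is $1$. If $\deg r_{j}=0$, then $r_{j}=1$ and we stop. Otherwise put $\eta_{j+1}:=\deg r_{j}$ and apply Lemma \ref{quot} to the balanced tuple $(G_{j},r_{j}^{1/\eta_{j+1}})$ on $X$. The resulting curve $X_{j+1}$ covers $X_{j}$, because $G_{j}$ is primitive. Let $g_{j+1}$ be the mean of $r_{j}$ on $X_{j+1}$. Then $G_{j+1}$ is primitive and $\deg r_{j+1}=o(\eta_{j+1})$. In particular $X_{j+1}\neq X_{j}$.

Since $X\to X_{0}$ has bounded degree, the process ends with
$$f=g_{0}\cdots g_{J},\qquad\deg g_{j}\asymp\eta_{j},\qquad\eta_{j+1}=o(\eta_{j}).$$
Define
$$\HH:=\liminf_{z\in X_{0}(\Qb)}\ \max_{x\mapsto z}h_{f}(x),$$
where the $\liminf$ is taken along complements of finite sets.

Each $g_{j}$ is a mean of $f$ or a ratio of two means. Hence $\ess(\bar L_{G_{j}})\ll\HH/\eta_{j}$. By Theorem \ref{prim}, $X_{j}$ has a model with
\begin{equation}\label{models}
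h(X_{j})+\bar N_{j}\cdot\bar L_{G_{j}}\ll\HH/\eta_{j}.
\end{equation}
In particular $\HH\gg1$. For a point $x$ of a curve above $X_{j}$, let $H_{j}(x)$ be the value of $H$ at its image in $X_{j}$.

By Lemma \ref{compare}, infinitely many $x$ satisfy $H_{j}(x)\ll\HH/\eta_{j}$ for all $j$. So Fact \ref{F.fam}(1) gives, for all $x$,
\begin{equation}\label{up}
H_{j}(x)\ll H_{i}(x)+\HH/\eta_{j}\qquad(i\le j).
\end{equation}
By \eqref{models} we have $\bar N_{j}\cdot\bar L_{g_{j}}\ll\HH$. So \eqref{easy} gives
\begin{equation}\label{punct}
\sum_{q\in X_{j}}|m_{q}(g_{j})|\,H_{j}(q)\ll\HH,\qquad h_{g_{j}}(x)\ll\eta_{j}H_{0}(x)+\HH.
\end{equation}
Away from the punctures of the $g_{j}$, Lemma \ref{compare} and then \eqref{punct} yield
\begin{equation}\label{low}
H_{0}(x)\ll h_{g_{0}}(x)+\HH,\qquad H_{0}(x)\ll h_{f}(x)+\HH.
\end{equation}

\subsection{Separating the punctures}

Choose positive rationals $1=\epsilon_{0},\epsilon_{1},\dots,\epsilon_{k}$, with $\epsilon_{l+1}=o(\epsilon_{l})$, representing the orders of magnitude of the non-zero $|m_{q}(g_{j})|$. We say that the term $m_{q}q$ of $\dv g_{j}$ has \textit{level} $l$ if $|m_{q}|\asymp\epsilon_{l}$. We give the same level to the terms of its pull-backs.

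Let $j(l)$ be the largest $j$ with $\epsilon_{l}\ll\eta_{j}$. Put $Y_{l}:=X_{j(l)}$ and $H^{l}:=H_{j(l)}$, so that $Y_{0}=X_{0}$ and $Y_{k}=X_{J}$. By \eqref{up} and \eqref{punct}, a term of level $l'\ge l$ on $Y_{l}$ is supported at a point with $H^{l}\ll\HH/\epsilon_{l'}$.

The terms of a given level need not form a principal divisor, so we correct them. Let $R$ be a large constant integer. \textit{Until the end of \S\ref{S.prod}, constants do not depend on $R$ unless we write $\ll_{R}$.} The terms $o(\cdot)$ are taken with $R$ fixed.

\begin{Lem}\label{split}
We can write $f=f_{0}\cdots f_{k}$, where $f_{l}$ is a tuple on $Y_{l}$ with $O(1)$ punctures, so that the following hold.
\begin{enumerate}
\item $\deg f_{l}\ll_{R}\epsilon_{l}$.
\item There is a set $S_{l}$ of punctures of $f_{l}$ on which $H^{l}\ll\HH/\epsilon_{l}$, such that
$$\sum_{q\notin S_{l}}|m_{q}(f_{l})|=o(\epsilon_{l}),\qquad\sum_{q\notin S_{l}}|m_{q}(f_{l})|\,H^{l}(q)\ll\HH/R.$$
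\item $\deg(f_{0}/g_{0})=o(1)$, and $h_{f_{0}/g_{0}}(z)\ll_{R}o(1)H_{0}(z)+\HH$ for general $z$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $l$. Let $g$ be the genus of $Y_{l}$, and take $p\in Y_{l}$ with $H^{l}(p)\ll\HH/\epsilon_{l}$. Consider the terms $m_{q}q$ of level $l'>l$ in the pull-backs to $Y_{l}$ of $\dv g_{0},\dots,\dv g_{j(l)}$.

For each of them, Fact \ref{F.fam}(3) gives an effective divisor $A_{q}$ of degree $g$ with $R(A_{q}-gp)\sim q-p$, whose points satisfy
\begin{equation}\label{Aq}
H^{l}\ll\frac{\HH}{\epsilon_{l}}+\frac{\HH}{R^{2}\epsilon_{l'}}.
\end{equation}
Let $\theta_{q}$ be a rational function with divisor $p+R(A_{q}-gp)-q$. We normalize it to be $1$ at a general point with $H^{l}\ll\HH/\epsilon_{l}$. Put
$$\Phi_{l}:=g_{0}\cdots g_{j(l)}\cdot\prod\theta_{q}^{m_{q}},$$
the product running over these terms. Thus each of them is replaced by its \textit{correction} $m_{q}(p+R(A_{q}-gp))$. We have $\Phi_{k}=f$. Define $f_{0}:=\Phi_{0}$ and $f_{l}:=\Phi_{l}/\Phi_{l-1}$.

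The divisor of $f_{l}$ is, up to signs, the sum of
\begin{itemize}
\item[(a)] the terms of level $l$,
\item[(b)] the corrections, made on $Y_{l-1}$, of terms of level $l$,
\item[(c)] the corrections, made on $Y_{l-1}$ or $Y_{l}$, of terms of level $l'>l$.
\end{itemize}
This gives (1). Let $S_{l}$ consist of the punctures occurring in (a) or (b). They have $H^{l}\ll\HH/\epsilon_{l}$ by \eqref{up} and \eqref{Aq}. In (c) the multiplicities are $\ll R\epsilon_{l'}$ and the points satisfy \eqref{Aq}. So their contribution to $\sum|m_{q}|H^{l}(q)$ is $\ll o(\HH)+\HH/R$, which gives (2).

For $l=0$, Fact \ref{F.fam}(2) gives $h(\theta_{q}(z))\ll_{R}H_{0}(z)+\HH/\epsilon_{l'}$. Multiplying by $|m_{q}|\asymp\epsilon_{l'}$ and summing gives (3).
\end{proof}

Put $r:=f/f_{0}$. For a constant tuple $a$, put $\Psi(a):=\bar L_{af_{0}}^{2}$, computed on $X_{0}$.

\begin{Lem}\label{slice}
There is $x_{*}\in X$, lying above no puncture of any $f_{l}$, with $H_{0}(x_{*})\ll_{R}\HH$ and $\Psi(r(x_{*}))\gg\HH$.
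\end{Lem}

\begin{proof}
By Lemma \ref{split}(3), $f_{0}$ is balanced with bounds independent of $R$. Choose $b$ with $\Psi(b)\le\inf\Psi+o(\HH)$. Then choose a general $z\in X_{0}$ with $h_{bf_{0}}(z)\ll\Psi(b)+o(\HH)$. By the definition of $\HH$, some $x_{*}$ above $z$ has $h_{f}(x_{*})\ge\HH/2$. By Lemma \ref{transl}(2),
$$\HH/2\le h_{bf_{0}}(z)+h(r(x_{*})/b)\ll\Psi(r(x_{*}))+o(\HH).$$

Next, $\Psi(1)\ll\ess(\bar L_{f_{0}})\ll_{R}\HH$ by Lemma \ref{split}(3). Hence $\Psi(b)$, $h(b)$ and $h_{f_{0}}(z)$ are all $\ll_{R}\HH$. Now \eqref{low} and Lemma \ref{split}(3) give $H_{0}(z)\ll_{R}\HH$.
\end{proof}

\subsection{One variable for each scale}\label{S.prod}

\begin{proof}[Proof of Theorem \ref{gen}]
Let $\psi$ be the uniformizer of Fact \ref{F.fam}(5) at the image of $x_{*}$ in $X_{0}$. Then $h_{\psi}\ll_{R}H_{0}+\HH$, and the punctures of $\psi$ have $H_{0}\ll_{R}\HH$ by Fact \ref{F.fam}(1).

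Put $e_{l}:=\epsilon_{l}+\deg f_{l}$ for $l\ge1$. On $Y_{0}\times\dots\times Y_{k}$ consider the tuple
$$F(y_{0},\dots,y_{k}):=f_{0}(y_{0})f_{1}(y_{1})\cdots f_{k}(y_{k}).$$
Resolve its indeterminacy without changing the locus where no $y_{l}$ is a puncture. On the resolution we define the nef bundle
$$\bar Q:=\bar L_{F}+\sum_{l\ge1}e_{l}\,p_{l}^{*}\bar L_{\psi},$$
where $\bar L_{F}$ is the sum of the pull-backs of $\Ob$ by the entries of $F$. The total degrees in the separate variables are $d_{0}=\deg f_{0}\asymp1$ and $d_{l}\asymp e_{l}$. Hence
$$\epsilon_{l}\ll d_{l}\ll_{R}\epsilon_{l},\qquad Q^{k+1}\ll e_{1}\cdots e_{k}.$$

The bundle $\bar L_{\psi}$ has a small section vanishing at the image of $x_{*}$. Cutting successively by its pull-backs under $p_{1},\dots,p_{k}$, we reach the curve $Y_{0}\times\{x_{*}\}\times\dots\times\{x_{*}\}$, on which $F=r(x_{*})f_{0}$. All bundles are nef, so the other components and the local terms contribute non-negatively. By Lemma \ref{slice},
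$$\bar Q^{k+2}\ge\bar L_{F}^{2}\cdot\prod_{l\ge1}e_{l}\,p_{l}^{*}\bar L_{\psi}\ge e_{1}\cdots e_{k}\,\Psi(r(x_{*}))\gg e_{1}\cdots e_{k}\,\HH.$$
By Fact \ref{F.vol}(1), some $m(\bar Q-2c_{0}\HH)$ has a non-zero section $\sigma$ of norm $\le1$ everywhere. Here $0<c_{0}\le1$ is a constant \textit{independent of $R$}. The poles of each entry of $F$ are bounded by the sum of those of its factors. So $\sigma$ defines an effective divisor of multidegree $(md_{l})$ on the product.

Suppose that the number of $x$ with $h_{f}(x)\le c_{0}\HH$ is unbounded. Let $n$ be a large constant. We can choose $n$ such points, with distinct images in $X_{0}$, lying above no puncture of $\psi$, the $g_{j}$ or the $f_{l}$. Their images give $n$ points of the product, distinct in every coordinate. By Lemma \ref{Dyson}, at one of them, say $P=(y_{l})$ coming from $x$, the index of $\sigma$ is at most some $\delta\ll n^{-1/(k+1)}$.

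By \eqref{low} and \eqref{up}, we have $H_{0}(x)\ll\HH$ and $H^{l}(y_{l})\ll\HH/\epsilon_{l}$. Since $F(P)=f(x)$ and $e_{l}=o(1)$ for $l\ge 1$,
$$h_{\bar Q}(P)\le c_{0}\HH+o(\HH).$$
On the other hand, apply Proposition \ref{Cauchy}, adding the punctures of $\psi$ to the sets $S_{l}$ of Lemma \ref{split} for $l\ge 1$. It gives
$$h_{\bar Q}(P)\ge2c_{0}\HH-C_{R}\sqrt{\delta}\,\HH-C\HH/R-o(\HH),$$
where $C$ is independent of $R$, and $C_{R}$ is independent of $n$. Taking first $R$ and then $n$ large gives a contradiction. As $\HH\gg1$, the theorem follows.
\end{proof}

\subsection{Proofs of the main theorems}\label{S.conseq}

\begin{proof}[Proof of Theorem \ref{main.ht}]
If the theorem fails for some $\chi$, then for each $\nu$ there is a counterexample with $c_{1}=1/\nu$ and $c_{2}=\nu$. By independence, $(a,b)\mapsto\deg(u^{a}v^{b})$ extends to a norm on $\mathbb{R}^{2}$. Approximating an Auerbach basis, we find monomials $w_{1},w_{2}$ with rational exponents such that
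$$\deg w_{i}=1,\qquad\deg(w_{1}^{a}w_{2}^{b})\ge(|a|+|b|)/3.$$

We check that $f:=(w_{1},w_{2})$ is balanced. For $m$ sufficiently divisible, let $m\Pi$ be the Newton polygon of the cycle $(w_{1}^{m},w_{2}^{m})_{*}U$ in $\mathbb{G}_{m}^{2}$. By Bernstein's theorem, $\deg(w_{1}^{a}w_{2}^{b})$ is $\sqrt{a^{2}+b^{2}}$ times the width of $\Pi$ perpendicular to $(a,b)$. So all widths of $\Pi$ are at least $1/3$. The cycle meets a general translate of itself in $2m^{2}\operatorname{area}(\Pi)$ points, counted with multiplicity. Hence $M_{f}^{2}=4\operatorname{area}(\Pi)\gg1$.

More than $\nu$ points satisfy $h_{f}\le2/\nu$. This contradicts Theorem \ref{gen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The curve, the units and any finite set of such points are defined over a finitely generated $\Qb$-algebra. A general specialization to $\Qb$ preserves the genus, the distinctness of the points and of the punctures, and the multiplicities in $\dv u$ and $\dv v$. So it preserves independence. Roots of unity have height zero, so there are at most $c_{2}(\chi)$ points.

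(2) Where $u=1$, the form $du/u$ vanishes to order $\operatorname{ord}_{x}(u-1)-1$. It has at most $\chi$ zeros in $U$, counted with multiplicity. So the gcd has degree at most $c_{2}(\chi)+\chi$.

(3) We use logarithmic differentiation, as in \cite{CZ}. The function $\gamma:=d\log u/d\log v$ has degree at most $\chi$. It is not constant, because the residues are integers and $u,v$ are independent. The curve $U':=U\setminus\gamma^{-1}\{0,1,\infty\}$ has $\chi(U')\le4\chi$, and carries the units
$$u':=(\gamma-1)u,\qquad v':=(1-\gamma)v/\gamma.$$
At a multiple zero of $1+u+v$ in $U'$ we have $\gamma u+v=0$, and hence $u'=v'=1$.

Direct computation gives $d\log u'=\gamma\,d\log v'$. So $u',v'$ are either independent or both constant. In the first case, (1) bounds the number of multiple zeros in $U$ by $c_{2}(4\chi)+3\chi$. In the second case, a multiple zero in $U'$ forces $u'\equiv v'\equiv1$, and then $1+u+v\equiv0$.
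\end{proof}

\appendix

\section{Heights and small sections}

\subsection{Review of known results}

\begin{Fac}\label{F.vol}
Let $\bar A,\bar B$ be nef and $\bar D$ integrable, on a projective variety of dimension $d$.
\begin{enumerate}
\item {\rm(Yuan \cite[Theorem 2.2]{Y1})} For $c\in\mathbb{R}$,
$$\avol(\bar A-\bar B+c)\ge\bar A^{d+1}-(d+1)\bar A^{d}\cdot\bar B+(d+1)\,c\vol(A-B).$$
A bundle of positive arithmetic volume has a small section.
\item {\rm(Zhang \cite{Zh1})} If $A$ is big, then $\bar A^{d+1}\le(d+1)A^{d}\ess(\bar A)$. If moreover $d=1$, then $\deg A\cdot\ess(\bar A)\le\bar A^{2}$.
\item {\rm(Chen \cite{Ch}, Yuan \cite{Y2})} If $\avol(\bar D)>0$ and $\epsilon>0$, then some birational pull-back of $\bar D$ is the sum of a nef bundle with top self-intersection $\ge\avol(\bar D)-\epsilon$ and a bundle with a small section.
\item Let $d=1$. If $\deg D=0$, then $\bar D^{2}\le0$ {\rm(the Faltings--Hriljac theorem, cf.\ \cite{YZ})}. If $\deg D>0$, then $\avol(\bar D)\ge\bar D^{2}$ {\rm(\cite[Proposition 3.3.3]{Au})}.
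\end{enumerate}
\end{Fac}

Yuan's theorem bounds the Euler characteristic $\chi_{\sup}$ when $c=0$. Scaling the norms gives the term in $c$, and Minkowski's theorem passes to $\avol$. The statements extend from hermitian to adelic bundles, and from ample to nef ones, by continuity of volumes \cite{Mo}.

\begin{Fac}\label{F.fam}
Let $X$ be a curve of genus $g$ with a model, and let $W\ge1$.
\begin{enumerate}
\item Infinitely many points have $h(y)\ll h(X)$. If infinitely many have $h(y)\ll W$, then $h(X)\ll W$.

Let $\pi\colon X\to X'$ be a covering of bounded degree between curves with models. If $H(y)+H(\pi y)\ll W$ for infinitely many $y$, then $H(y)+W\asymp H(\pi y)+W$ for all $y$.
\item Let $\psi$ be a rational function of bounded degree whose punctures have $H\ll W$. Away from them, $h(\psi(y)/\psi(y'))\ll H(y)+H(y')+W$.
\item We have $|q-p|^{2}\ll H(q)+H(p)$. Given $p\in X$, every point $a$ of the Jacobian is the class of $A-gp$ for an effective divisor $A$ whose points have $H\ll H(p)+|a|^{2}$.
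\item If $g\ge2$, then in some tricanonical model
$$H(y)\ll\max\{1,h_{\rm Fal}(X)\}+|(2g-2)y-K_{X}|^{2}.$$
\item Each $y$ has a uniformizer $t$, a ratio of linear forms, with $h(t(q))\ll H(y)+H(q)$ for all $q$. There are radii $r_{\p}\le1$, almost all equal to $1$, with $\sum_{\p}\log(1/r_{\p})\ll H(y)$, such that the local inverse of $t$ extends to an analytic map from $\{|t|_{\p}<r_{\p}\}$ to $X$.
\end{enumerate}
\end{Fac}

These are instances of the height machine in families of finite type. Suppose one point determines another, up to finitely many choices, through a fixed constructible relation. Then the height of the second is $\ll1$ plus that of the first, by noetherian induction.

This gives (1) and (2), since a curve of bounded degree, such as $X$ or the graph of $\pi$, is determined by boundedly many of its points. For (3) and (4), choose constructible multisections of $\operatorname{Sym}^{g}X\to\operatorname{Jac}X$ and of the map from the tricanonical Hilbert scheme to moduli. Then use the Silverman--Tate comparison of heights \cite{Si}, the Torelli theorem, and the comparison of $h_{\rm Fal}$ with a moduli height \cite{Fa}.

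For (5), project $X$ to a plane curve $w=G(t,w)$, where $y$ maps to the origin and $G\in(t,w)^{2}$ has height $\ll H(y)$. The solution $w(t)$ converges for $|t|_{\p}<1/(C_{\p}\max\{1,|G|_{\p}\})$, with $C_{\p}$ bounded and equal to $1$ at finite places.

\begin{Fac}\label{F.Bog}
\begin{enumerate}
\item {\rm(\cite[Theorem 1.1]{Y3}, after \cite{DGH,Ku})} If $g\ge2$ and $x'\in X$, then all but finitely many $x$ satisfy
$$|x-x'|^{2}\gg\max\{1,h_{\rm Fal}(X)\}+|(2g-2)x'-K_{X}|^{2}.$$
\item {\rm(\cite{BSc}, after Beukers and Zagier)} If $a_{0},a_{1},a_{2}\in\Qb\setminus\{0,1\}$ are distinct, then
$$\sum_{i=1,2}\Bigl(h\Bigl(\frac{a_{i}}{a_{0}}\Bigr)+h\Bigl(\frac{1-a_{i}}{1-a_{0}}\Bigr)\Bigr)$$
is at least a positive absolute constant.
\end{enumerate}
\end{Fac}

\subsection{The index}

Let $Y_{0},\dots,Y_{k}$ be curves, with $k$ bounded. The \textit{index} of a section or divisor at a point of their product, with weights $(md_{l})$, is the minimum of $\sum\alpha_{l}/(md_{l})$ over the monomials $t^{\alpha}$ occurring in its local equation.

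\begin{Lem}\label{Dyson}
Let $Z$ be an effective divisor of multidegree $(md_{l})$, where $d_{l+1}=o(d_{l})$. Let $n$ be a large constant. Among any $n$ points which are distinct in every coordinate, there is one where $Z$ has index $\ll n^{-1/(k+1)}$. The constant depends only on $k$ and the genera.
\end{Lem}

\begin{proof}
Take maps $Y_{l}\to\PP^{1}$ of a common bounded degree $e$ which are \'etale at the given coordinates and separate them. The push-forward of $Z$ has multidegree $(e^{k}md_{l})$. With these weights, its indices are at least $e^{-k}$ times those of $Z$. If they are all at least $\delta$, where $\delta\le1$, then Dyson's lemma in the form of Esnault and Viehweg \cite{EV} gives
\[
\frac{n\,\delta^{k+1}}{(k+1)!}\le\prod_{l}\Bigl(1+(n-2)\sum_{i>l}\frac{d_{i}}{d_{l}}\Bigr)=1+o(1).\qedhere
\]
\end{proof}

Now give each $Y_{l}$ a model and a tuple $(w_{a,l})_{1\le a\le r}$, of degree $d_{l}>0$ and with multiplicities $m_{q}$. Let $S_{l}$ be any subset of its punctures. Put $F_{a}:=\prod_{l}w_{a,l}(y_{l})$. On a resolution of the product, put $\bar D:=\sum_{a}\pm F_{a}^{*}\Ob$, with any choice of signs.

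\begin{Prop}\label{Cauchy}
Let $P=(y_{l})$ be a point such that no $y_{l}$ is a puncture. Suppose that $m(\bar D-\lambda)$ has a section $\sigma$, of norm $\le1$ everywhere, whose index at $P$ is at most $\delta\in(0,1/2]$. Then
\begin{multline*}
h_{\bar D}(P)\ge\lambda-C\sqrt{\delta}\sum_{l}d_{l}\Bigl(H(y_{l})+\sum_{q\in S_{l}}H(q)\Bigr)\\
-C\sum_{l}\sum_{q\in Y_{l}\setminus S_{l}}|m_{q}|\bigl(H(y_{l})+H(q)\bigr).
\end{multline*}
The constant $C$ depends only on the bounds for $k$, $r$, the models and the numbers of punctures.
\end{Prop}

\begin{proof}
Replacing $\sigma$ by a power, we may assume that $m$ is as divisible as we need. Take $t_{l}$ and $r_{l,\p}$ at $y_{l}$ from Fact \ref{F.fam}(5). The discs embed into $Y_{l}$. Shrink them so that $r_{l,\p}\le|t_{l}(q)|_{\p}$ for all $q\in S_{l}$ with $t_{l}(q)\ne0,\infty$. They then avoid $S_{l}$, and
\begin{equation}\label{radii}
\sum_{\p}\log(1/r_{l,\p})\ll H(y_{l})+\sum_{q\in S_{l}}H(q).
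\end{equation}

Fix $\p$, and let $\iota$ be $1$ or $0$ according as $\p$ is archimedean or not. On the $l$-th disc, write $w=w_{a,l}$ as
$$w=\omega\cdot\prod_{q}(t_{l}-t_{l}(q))^{\operatorname{ord}_{q}w},$$
where $q$ runs over the punctures in the disc. We claim that
\begin{equation}\label{osc}
\bigl|\log|\omega(t_{l})/\omega(0)|_{\p}\bigr|\ll\iota\,\delta\deg w\qquad\text{for }|t_{l}|_{\p}<\delta^{\iota}r_{l,\p}.
\end{equation}
At a finite place, a unit on a disc has constant absolute value.

At an archimedean place, we may assume by homogeneity that $w$ is a rational function. A zero-free holomorphic function on a disc of radius $\rho$ which takes each value at most $N$ times has $|w'/w|\le4N/\rho$ at the centre \cite[Theorem 5.1]{Ha}. There are boundedly many punctures, so some circle $|t_{l}|=\rho'$ with $r_{l,\p}/2\le\rho'\le3r_{l,\p}/4$ has distance $\gg r_{l,\p}$ from all of them. On this circle $|\omega'/\omega|\ll\deg w/r_{l,\p}$. The maximum principle gives \eqref{osc}.

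Regard $\sigma$ as a rational function. Then
$$\tfrac1m\log|\sigma|_{\p}\le-\iota\lambda+\sum_{a}\pm\log^{+}|F_{a}|_{\p}.$$
Put
$$\beta:=\prod_{l,q}\Bigl(\frac{t_{l}-t_{l}(q)}{r_{l,\p}}\Bigr)^{m|m_{q}|},\qquad b_{\p}:=-\tfrac1m\log|\beta(P)|_{\p}\ge0,$$
the product running over the punctures in the discs. Only the absolute value of the constant factor in $\beta$ matters.

We have $|x-x_{0}|+x\le-x_{0}+2\max\{x,0\}$ for real $x$ and $x_{0}\le0$. Apply this with $x=\log(|t_{l}-t_{l}(q)|_{\p}/r_{l,\p})$, and with $x_{0}$ its value at $t_{l}=0$. Together with \eqref{osc}, it gives on the polydisc of radii $\delta^{\iota}r_{l,\p}$ the bound
$$\tfrac1m\log|\sigma\beta|_{\p}\le-\iota\lambda+\sum_{a}\pm\log^{+}|F_{a}(P)|_{\p}+b_{\p}+\iota C\sum_{l}\Bigl(\delta d_{l}+\sum_{q\notin S_{l}}|m_{q}|\Bigr).$$
In particular $\sigma\beta$ is analytic there.

Let $t^{\alpha}$ realize the index of $\sigma$, with coefficient $\xi\in\Qb^{*}$. Then $\alpha_{l}\le\delta md_{l}$, and the coefficient of $t^{\alpha}$ in $\sigma\beta$ is $\xi\beta(P)$. By Cauchy's inequality, $\frac1m\log|\xi|_{\p}$ is at most the right hand side above plus
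$$b_{\p}+\sum_{l}\delta d_{l}\log\frac{1}{\delta^{\iota}r_{l,\p}}.$$
Now sum over $\p$ and use the product formula. The assertion follows from \eqref{radii}, from $\delta\log(1/\delta)\ll\sqrt{\delta}$, and from
\[
\sum_{\p}b_{\p}\le\sum_{l}\sum_{q\notin S_{l}}|m_{q}|\,h(t_{l}(q)).\qedhere
\]
\end{proof}

\begin{thebibliography}{BMZ}

\bibitem[AR]{AR} N.~Ailon, Z.~Rudnick, \textit{Torsion points on curves and common divisors of $a^k-1$ and $b^k-1$}, Acta Arith. 113 (2004).

\bibitem[Au]{Au} P.~Autissier, \textit{Points entiers sur les surfaces arithm\'etiques}, J. reine angew. Math. 531 (2001).

\bibitem[BSc]{BSc} F.~Beukers, H.~P.~Schlickewei, \textit{The equation $x+y=1$ in finitely generated groups}, Acta Arith. 78 (1996).

\bibitem[BSm]{BSm} F.~Beukers, C.~J.~Smyth, \textit{Cyclotomic points on curves}, in Number Theory for the Millennium I, A~K~Peters (2002).

\bibitem[BMZ]{BMZ} E.~Bombieri, D.~Masser, U.~Zannier, \textit{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999).

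\bibitem[Ch]{Ch} H.~Chen, \textit{Arithmetic Fujita approximation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem[CZ]{CZ} P.~Corvaja, U.~Zannier, \textit{Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. 17 (2008).

\bibitem[DGH]{DGH} V.~Dimitrov, Z.~Gao, P.~Habegger, \textit{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[DZ]{DZ} P.~Dolce, F.~Zucconi, \textit{Uniform bounds for singularities of curves in abelian varieties}, arXiv:2612.13526.

\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, \textit{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. 78 (1984).

\bibitem[Fa]{Fa} G.~Faltings, \textit{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[Ha]{Ha} W.~K.~Hayman, \textit{Multivalent Functions}, 2nd ed., Cambridge Univ. Press (1994).

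\bibitem[Ku]{Ku} L.~K\"uhne, \textit{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[Mo]{Mo} A.~Moriwaki, \textit{Continuity of volumes on arithmetic varieties}, J. Algebraic Geom. 18 (2009).

\bibitem[Os]{Os} A.~Ostafe, \textit{On some extensions of the Ailon--Rudnick theorem}, Monatsh. Math. 181 (2016).

\bibitem[Si]{Si} J.~H.~Silverman, \textit{Heights and the specialization map for families of abelian varieties}, J. reine angew. Math. 342 (1983).

\bibitem[Ul]{Ul} E.~Ullmo, \textit{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. 147 (1998).

\bibitem[Vo]{Vo} P.~Vojta, \textit{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem[Y1]{Y1} X.~Yuan, \textit{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Y2]{Y2} X.~Yuan, \textit{On volumes of arithmetic line bundles}, Compos. Math. 145 (2009).

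\bibitem[Y3]{Y3} X.~Yuan, \textit{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem[YZ]{YZ} X.~Yuan, S.~Zhang, \textit{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\bibitem[Zh1]{Zh1} S.~Zhang, \textit{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\bibitem[Zh2]{Zh2} S.~Zhang, \textit{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).

\end{thebibliography}

\end{document}
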